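\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sF}{\mathsf{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Stability of the rotating string with massive ends]{Nonlinear stability of the rotating relativistic string with massive ends}
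\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A relativistic string with point masses at its ends sweeps out a timelike minimal surface with a free boundary.
We prove that the uniformly rotating string, the classical model of a meson, is nonlinearly stable in Minkowski space $\R^{1,d}$ for every $d\geq2$, all positive masses and all angular velocities.
Stability was previously known for the linearized equations.
The proof uses a coercive conserved quantity formed from the curvatures of the two generating null curves.
We also show that a string in $\R^{1,2}$ that starts without flat points stays smooth and embedded for all time, and we give a Lax pair and infinitely many local conservation laws in every dimension.
\end{abstract}

\maketitle

\section{Introduction}
Two point masses joined by a relativistic string have served as a model of a meson since the work of Chodos and Thorn in 1974 \cite{CT} (see also \cite{BN}).
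The world sheet is a timelike minimal surface, and the tension of the string accelerates the masses along its two edges.
The basic solution is a segment in uniform rotation, whose world sheet is a piece of a helicoid.
It is used to describe the Regge trajectories of mesons \cite{SW1}, and it is the background for the semiclassical quantization of the model \cite{Zahn,SW2}.

These applications presuppose that the rotation is stable.
Barbashov and Sharov \cite{BS} solved the initial-boundary value problem by continuing the two null curves that generate the world sheet, although the resulting map need not remain an immersion.
Sharov \cite{Sharov} asked whether disturbances of the rotation grow with time.
He showed that all frequencies of the linearized problem are real, and he saw no growth in numerical solutions.
As far as we know, the nonlinear question has remained open, even in the weak form of whether a nearby string stays free of cusps.
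The linear theory does not decide it, because a disturbance never disperses and undergoes infinitely many nonlinear reflections.
For open strings in anti-de Sitter space, reflections under certain boundary conditions are observed to produce turbulence \cite{IMY}.

In this paper, we prove nonlinear stability in $\R^{1,d}$ for all $d\geq 2$, all positive masses and all angular velocities.
Suppose that the initial position and velocity are within a small distance $\delta$ of those of a rotating string in $H^4\times H^3$, with the velocities of the masses also within $\delta$.
Then the string stays smooth and embedded for all time, and it stays within $C\delta$ of the rotating string, up to translation and phase (see Theorem \ref{theo:stability}).

We parametrize both generating null curves by pseudo-arclength.
Barbashov and Chervyakov \cite{BC} and W\k{e}grzyn \cite{Wegrzyn} showed that the world sheet is a strip of constant width in this gauge.
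For $d=2$, the boundary conditions were written in terms of Schwarzian derivatives in \cite{BC}, and Barbashov \cite{Barbashov} deduced constants of motion for those solutions whose edges have periodic torsion.
We also use the lightlike curvatures of the generating curves as invariants of the surface, as Akamine, Cho and Ogata \cite{ACO} did to characterize timelike Thomsen surfaces in $\R^{1,2}$.
The new ingredient is a quantity that is conserved for all non-degenerate strings in every dimension (see Proposition \ref{prop:energy}).
It is the squared $L^2$-distance of the curvatures from constants, plus a non-negative term for each mass.
It then serves as a Lyapunov function, in the manner familiar from the Korteweg--de Vries equation \cite{Benjamin}.

We then turn to large solutions.
In $\R^{1,2}$, a string whose world sheet has no flat point at the initial time stays smooth and embedded forever (see Theorem \ref{theo:plane}).
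Closed strings in $\R^{1,2}$, in contrast, always become singular (see \cite{NT}).

In the appendix, we construct a Lax pair and infinitely many local conservation laws (see Propositions \ref{prop:lax} and \ref{prop:higher}).
With them we bound all derivatives of a non-degenerate string uniformly in time (see Theorem \ref{theo:allorders}).

\section{Strings with massive ends and their generating null curves}
In this section, we describe a string by two null curves, each of which is obtained from the other by reflection at a mass.
We then compute how a reflection changes the curvatures.

\subsection{Strings and their states}
Let $d\geq2$, and let $\R^{1,d}$ carry the metric $\ip{Y}{Z}=-Y^0Z^0+Y^1Z^1+\dots+Y^dZ^d$.
We write $|\cdot|$ for Euclidean norms and $\ve_1,\dots,\ve_d$ for the standard basis of $\R^d$.
We choose units in which the tension is $1$, fix masses $m_0,m_1>0$, and put $k_i=1/m_i$.

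A \emph{string} on an open interval $I$ is a smooth timelike immersion
\[
X\colon I\times[0,1]\to\R^{1,d},\qquad X(t,\xi)=(t,x(t,\xi)),
\]
with vanishing mean curvature vector, whose edges $X(\cdot,0)$ and $X(\cdot,1)$ are timelike and satisfy
\begin{equation}\label{eq:edge}
m_i\frac{dU_i}{d\tau}=n_i,\qquad i=0,1.
\end{equation}
Here $\tau$ is proper time on the $i$-th edge, $U_i$ is its future unit tangent, and $n_i$ is its inward unit conormal.
We identify strings that differ by a reparametrization preserving each edge.
The following description in the orthonormal gauge is standard (see \cite{BN}). The function $\sigma$ is the conjugate of $t$, which solves the wave equation on the world sheet.

\begin{fact}\label{fact:gauge}
A string has global coordinates $(t,\sigma)$, with $\sigma_0(t)\leq\sigma\leq\sigma_1(t)$ and $|\sigma_i'|<1$, in which
\[
X=\tfrac12\bigl(\alpha(t+\sigma)+\beta(t-\sigma)\bigr).
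\]
Here $\alpha$ and $\beta$ are null curves whose velocities have time component $1$.
The momentum and the angular momentum
\[
P=\int_{\sigma_0}^{\sigma_1} X_t\,d\sigma+\sum_i m_iU_i,\qquad
\int_{\sigma_0}^{\sigma_1} X\wedge X_t\,d\sigma+\sum_i m_i\,X(t,\sigma_i)\wedge U_i
\]
do not depend on $t$.
\end{fact}

At a fixed time $t$, put $\ell=\sigma_1-\sigma_0$ and $y=\sigma-\sigma_0\in[0,\ell]$.
The vectors $\va(y)=x_t+x_\sigma$ and $\vb(y)=x_t-x_\sigma$ have unit length.
We call $D(t)=(\ell,\va,\vb,U_0,U_1)$ the \emph{state} at time $t$. It consists of the Cauchy data modulo translations.
The immersion condition reads $\va\neq\vb$.
We compare states by the $O(d)$-invariant distance
\begin{multline*}
\dist(D,\hat D)=|\ell-\hat\ell|+\|\va(\ell\,\cdot)-\hat\va(\hat\ell\,\cdot)\|_{H^3(0,1)}+\|\vb(\ell\,\cdot)-\hat\vb(\hat\ell\,\cdot)\|_{H^3(0,1)}\\
+|U_0-\hat U_0|+|U_1-\hat U_1|.
\end{multline*}
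A state is \emph{non-degenerate} if $\va_y$ and $\vb_y$ vanish nowhere.
Equivalently, the second fundamental form is non-zero on both null directions at that time.
For $d=2$ this says that the Gaussian curvature does not vanish.

\begin{example}\label{ex:rotating}
Given $\omega>0$, let $\vartheta_i\in(0,\pi/2)$ be the solution of $m_i\omega\sin\vartheta_i=\cos^2\vartheta_i$.
The \emph{rotating string} of \cite{CT} is
\[
x_*(t,\sigma)=\frac{\sin\omega\sigma}{\omega}\,(\cos\omega t\;\ve_1+\sin\omega t\;\ve_2),\qquad -\vartheta_0\leq\omega\sigma\leq\vartheta_1.
\]
We mark its quantities with an asterisk.
The vectors $\va_*$ and $\vb_*$ run along a great circle with speed $\omega$, so the states $D_*(t)$ are non-degenerate.
The spatial part of $P_*$ vanishes, since it is constant and also rotates with the string.
\end{example}

\subsection{Frames of non-degenerate null curves}
A future-directed null curve $\gamma(r)$ is \emph{non-degenerate} if $\ip{\gamma_{rr}}{\gamma_{rr}}>0$.
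Its \emph{pseudo-arclength} $s$ is then defined by $ds=\ip{\gamma_{rr}}{\gamma_{rr}}^{1/4}dr$, which does not depend on the parameter $r$ \cite{Bonnor}.
With $'=d/ds$, put
\[
A=\gamma',\qquad E=A',\qquad p=\tfrac12\ip{A''}{A''},\qquad N=A''+pA.
\]
Then $A$ and $N$ are null, $\ip AN=-1$, and $E$ is a unit vector orthogonal to both.
Let $F_1,\dots,F_{d-2}$ be an orthonormal frame of $\{A,E,N\}^\perp$ with $\ip{F_i'}{F_j}=0$.
The frame $\cF=(A,E,N,F_1,\dots,F_{d-2})$ satisfies
\begin{equation}\label{eq:frenet}
A'=E,\qquad E'=N-pA,\qquad N'=-pE+\sum_jq_jF_j,\qquad F_j'=q_jA
\end{equation}
for a function $q$ with values in $\R^{d-2}$, which is unique up to a constant orthogonal matrix.
For $d=2$ there is no $q$, and $2p$ is the lightlike curvature used in \cite{ACO}.

\begin{lemm}\label{lemm:jets}
Write $A=A^0\,(1,\va)$ and regard $\va$ as a function of $y=\pm\gamma^0+\mathrm{const}$.
\begin{enumerate}
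\item The vectors $\va,\va_y,\va_{yy}$ are smooth functions of $\cF$. The vector $\va_{yyy}$ is an affine function of $(p,q)$ whose coefficients are smooth in $\cF$.
\item The vectors $A,E,N$ are smooth functions of $(\va,\va_y,\va_{yy})$ for $\va_y\neq0$. Both $p$ and $\sum q_jF_j$ are affine functions of $\va_{yyy}$ whose coefficients are smooth in $(\va,\va_y,\va_{yy})$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take the sign $+$, so that $d/dy=(A^0)^{-1}d/ds$. By \eqref{eq:frenet},
\[
(0,\va_y)=\frac{A^0E-E^0A}{(A^0)^3},\qquad
(0,\va_{yy})=\frac{A^0N-N^0A}{(A^0)^4}-\frac{3E^0(A^0E-E^0A)}{(A^0)^5}.
\]
One more differentiation gives (1).
Conversely, $A^0=|\va_y|^{-1/2}$ determines $A$ and $E=A^0A_y$.
The second formula then gives a vector $N_1$ that equals $N$ modulo $A$, and $N=N_1+\frac12\ip{N_1}{N_1}A$.
Finally, $p$ and $\sum q_jF_j$ are read off from $N'=A^0N_y$.
\end{proof}

\subsection{Reflection at a massive end}
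Let $A(r)$ be the velocity of a future-directed null curve, let $k>0$, and let $U(r)$ be a future unit timelike field.
We call $\tilde A$ the \emph{reflection of $A$ at $U$} if
\begin{equation}\label{eq:reflection}
U_r=k(A-\rho U),\qquad \tilde A=2\rho U-A,\qquad\text{where }\rho=-\ip AU>0.
\end{equation}
This condition is invariant under increasing changes of parameter.

Parametrize an edge of a string by $r$, and parametrize the generating curves so that this edge is $\frac12(\alpha(r)+\beta(r))$.
On the edge $i=0$, put $A=\alpha_r$ and $\tilde A=\beta_r$. On the edge $i=1$, put $A=\beta_r$ and $\tilde A=\alpha_r$.
In both cases
\[
\tfrac12(A+\tilde A)=\rho U_i,\qquad \tfrac12(A-\tilde A)=\rho\,n_i,\qquad d\tau=\rho\,dr,\qquad \rho=-\ip{A}{U_i}.
\]
Hence \eqref{eq:edge} is equivalent to \eqref{eq:reflection} with $U=U_i$ and $k=k_i$.
This is the form of the boundary condition used in \cite{Sharov}.

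\begin{lemm}\label{lemm:reflection}
A reflection satisfies $\ip{\tilde A_r}{\tilde A_r}=\ip{A_r}{A_r}$, so it preserves non-degeneracy and pseudo-arclength.
Suppose that $r=s$ is pseudo-arclength, and write
\[
U=\zeta A+\eta E+\rho N+\sum_jw_jF_j,\qquad \zeta=\frac{1+\eta^2+|w|^2}{2\rho}.
\]
Then
\begin{equation}\label{eq:ode}
\rho'=-\eta-k\rho^2,\qquad \eta'=p\rho-\zeta-k\rho\eta,\qquad w'=-\rho(q+kw).
\end{equation}
With $JY=-Y-2\ip YUU$ and $h=2k\rho$, a frame of the reflected curve is
\begin{equation}\label{eq:newframe}
\tilde A=JA,\qquad \tilde E=J(E-hA),\qquad \tilde N=J\bigl(N-hE+\tfrac12h^2A\bigr),\qquad \tilde F_j=JF_j,
\end{equation}
and its curvatures are
\begin{equation}\label{eq:newcurv}
\tilde p=p+4k\rho',\qquad \tilde q=q+2kw.
\end{equation}
\end{lemm}

\begin{proof}
The map $J$ is a Lorentz transformation that fixes $U$, and $\tilde A=JA$.
By \eqref{eq:reflection}, any field $Y$ satisfies
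\[
(JY)_r=J\nabla Y,\qquad \nabla Y:=Y_r+2k\bigl(\ip YUA-\ip YAU\bigr).
\]
In particular $\nabla A=A_r-hA$, which proves the first claim.
Differentiating $\rho=-\ip AU$, $\eta=\ip EU$ and $w_j=\ip{F_j}U$ gives \eqref{eq:ode}.
Next, $\nabla E=N-pA+2k\eta A$, and $2k\eta=-h'-h^2/2$ by \eqref{eq:ode}. Therefore
\[
\nabla(E-hA)=\bigl(N-hE+\tfrac12h^2A\bigr)-(p+2h')A,\qquad \nabla F_j=(q_j+2kw_j)A.
\]
The vector $N-hE+\frac12h^2A$ is null and has inner product $-1$ with $A$.
Comparison with \eqref{eq:frenet} gives \eqref{eq:newframe} and \eqref{eq:newcurv}.
\end{proof}

Eliminating $\eta$ and $\zeta$ from \eqref{eq:ode}, we find
\begin{equation}\label{eq:key}
p+2k\rho'=-\frac{\rho''}{\rho}+\frac{1+\rho'^2+|w|^2}{2\rho^2}-\frac{k^2\rho^2}{2}.
\end{equation}

\begin{rema}
For $d=2$, formulas \eqref{eq:newcurv} and \eqref{eq:key} are equivalent to the boundary equations of \cite{BC} (see \cite[(13)--(17)]{Barbashov}).
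\end{rema}

\subsection{Continuation of the generating null curves}
The next proposition is the continuation method of \cite{BS}, written in the gauge of \cite{BC,Wegrzyn}.

\begin{prop}\label{prop:extension}
Let $X$ be a string on $I\ni0$ whose state $D(0)$ is non-degenerate, and put
\begin{equation}\label{eq:L}
L=\int_0^\ell\bigl(|\va_y|^{1/2}+|\vb_y|^{1/2}\bigr)\,dy.
\end{equation}
Then $L$ does not depend on time.
In suitable pseudo-arclength parameters, $X=\frac12(\alpha(u)+\beta(v))$ on a part of the strip $0\leq u-v\leq L$.
The curves $\alpha,\beta$ and the fields $U_0,U_1$ extend smoothly and uniquely to $\R$ so that, with $A=\alpha'$ and $B=\beta'$,
\begin{equation}\label{eq:system}
\begin{aligned}
B(s)&\text{ is the reflection of $A(s)$ at $U_0(s)$, with $k=k_0$,}\\
A(s+L)&\text{ is the reflection of $B(s)$ at $U_1(s)$, with $k=k_1$.}
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
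On a compact subinterval of $I$, the width $\ell$ is bounded below, so a broken characteristic reaches $t=0$ after finitely many reflections.
By Lemma \ref{lemm:reflection}, $\alpha$ and $\beta$ are therefore non-degenerate, and their pseudo-arclengths satisfy $du=dv$ along each edge.
We normalize them so that $u=v$ on the edge $i=0$.
At a fixed time, $u$ increases and $v$ decreases with $y$. So the constant value of $u-v$ on the other edge is \eqref{eq:L}.

A solution of the differential equation in \eqref{eq:reflection} that starts on the future unit hyperboloid stays on it.
There $\rho>0$, and hence $U^0_r\leq kA^0$.
Thus $U$ exists in the forward direction as long as $A$ does.

Let the ends at $t=0$ be $(u,v)=(s_0,s_0)$ and $(s_1+L,s_1)$.
Then $A$ is known near $[s_0,s_1+L]$ and $B$ is known near $[s_1,s_0]$.
The first line of \eqref{eq:system} continues $U_0$ and $B$ up to $s_1+L$.
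The second line then continues $U_1$ up to $s_1+L$ and $A$ up to $s_1+2L$.
We repeat these two steps indefinitely.
Each step prolongs a solution of a smooth ordinary differential equation, so the result is smooth and unique, and it agrees with $X$ where $X$ is defined.
The backward continuation is the same, because \eqref{eq:reflection} is unchanged if we reverse $r$ and exchange $A$ with $\tilde A$.
\end{proof}

From now on, $X$ denotes the extended map on the whole strip.
It is a timelike immersion with zero mean curvature wherever $A(u)$ and $B(v)$ are not parallel.
We write $\rho_0,\eta_0,w_0$ for the coordinates of $U_0$ in the frame $\cF_\alpha$, and $\rho_1,\eta_1,w_1$ for those of $U_1$ in $\cF_\beta$.

We call $(s_0,s_1)$ a \emph{cut} if $s_1\leq s_0\leq s_1+L$. For every cut,
\begin{equation}\label{eq:P}
P=\frac12\int_{s_0}^{s_1+L}A\,du+\frac12\int_{s_1}^{s_0}B\,dv+m_0U_0(s_0)+m_1U_1(s_1).
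\end{equation}
Indeed, this is the definition of $P$ for the cut at $t=0$, and both partial derivatives of the right side vanish by \eqref{eq:system}.

\section{Stability of the rotating string}
In this section, we construct a non-negative conserved quantity that vanishes on the rotating string.
We then show that this quantity, together with $L$ and the classical conservation laws, controls the state.

\subsection{A coercive conserved quantity}
Fix $c\in\R$. The function
\[
V(\rho)=\frac1\rho+\frac{k^2\rho^3}{3}+2c\rho,\qquad \rho>0,
\]
tends to infinity at both ends of its domain, and $V''=2\rho^{-3}+2k^2\rho$ has a positive lower bound.
For a non-degenerate null curve and a reflection of it, we define
\[
\mu_c=(p-c)^2+2|q|^2,\qquad
W_c=4k\left(\frac{\rho'^2+|w|^2}{\rho}+V(\rho)-\min V\right).
\]
Both are non-negative.

\begin{lemm}\label{lemm:flux}
Every reflection of a non-degenerate null curve satisfies $\mu_c-\tilde\mu_c=W_c'$.
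\end{lemm}

\begin{proof}
By \eqref{eq:newcurv} and \eqref{eq:key},
\[
(\tilde p-c)^2-(p-c)^2=8k\rho'(p+2k\rho'-c)
=-4k\left(\frac{\rho'^2}{\rho}+V(\rho)\right)'+\frac{4k|w|^2\rho'}{\rho^2}.
\]
By \eqref{eq:newcurv} and \eqref{eq:ode},
\[
2|\tilde q|^2-2|q|^2=8k\,w\cdot(q+kw)=-\frac{4k(|w|^2)'}{\rho}.
\]
The sum of the two right sides is $-W_c'$.
\end{proof}

\begin{prop}\label{prop:energy}
In the setting of Proposition \ref{prop:extension}, the number
\[
\cE_c=\int_{s_0}^{s_1+L}\mu_c^\alpha\,du+\int_{s_1}^{s_0}\mu_c^\beta\,dv+W_{c,0}(s_0)+W_{c,1}(s_1)
\]
does not depend on the cut. In particular, for all $s\in\R$ and $i=0,1$,
\begin{equation}\label{eq:bounds}
\int_s^{s+L}\mu_c^\alpha\,du\leq\cE_c,\qquad \int_{s-L}^{s}\mu_c^\beta\,dv\leq\cE_c,\qquad W_{c,i}(s)\leq\cE_c.
\end{equation}
\end{prop}

\begin{proof}
The two partial derivatives are
\[
-\mu_c^\alpha(s_0)+\mu_c^\beta(s_0)+W_{c,0}'(s_0)\quad\text{and}\quad \mu_c^\alpha(s_1+L)-\mu_c^\beta(s_1)+W_{c,1}'(s_1).
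\]
They vanish by \eqref{eq:system} and Lemma \ref{lemm:flux}.
For \eqref{eq:bounds}, use the cuts $(s,s)$ and $(s,s-L)$.
\end{proof}

By \eqref{eq:bounds} and $\eta=-\rho'-k\rho^2$, the functions $\rho_i$, $1/\rho_i$, $\eta_i$ and $w_i$ are bounded on $\R$.
It follows that the extension covers all times.
Indeed, $\frac{d}{ds}X^0(s,s)=\rho_0U_0^0\geq\inf\rho_0>0$, and $X^0$ has positive derivatives in $u$ and $v$.
Hence $(X^0,(u-v)/L)$ is a diffeomorphism of the strip onto $\R\times[0,1]$.
The state $D(t)$ is thus defined for every $t\in\R$, and \emph{the extended map is a string on $\R$ if $\va\neq\vb$ everywhere}.

\subsection{Comparison with the rotating string}
Fix $\omega>0$ and put $c=\omega/2$.
Up to a rotation, each generating curve of the rotating string has velocity
\[
\omega^{-1/2}\bigl(1,\cos(\sqrt\omega\,s),\sin(\sqrt\omega\,s),0,\dots,0\bigr),
\]
so that $p=c$ and $q=0$.
At its ends, $w_{i*}=0$ and $\rho_{i*}=\omega^{-1/2}\cos\vartheta_i$ is constant.
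By \eqref{eq:key}, $\rho_{i*}$ is a critical point of $V$ for $k=k_i$, hence its minimum point.
Therefore $\cE_c=0$ for the rotating string.

In the rest of this section, $X$ is a string defined near $t=0$, and
\[
\delta=\dist(D(0),D_*(0))
\]
is small.
The smallness threshold and the constants in $O(\cdot)$ depend only on $d,m_0,m_1$ and $\omega$.

\begin{lemm}\label{lemm:initial}
The state $D(0)$ is non-degenerate, and
\[
\cE_c=O(\delta^2),\qquad L=L_*+O(\delta),\qquad P=P_*+O(\delta).
\]
\end{lemm}

\begin{proof}
The embedding $H^3(0,1)\subset C^2[0,1]$ gives non-degeneracy and the estimates for $L$ and $P$.
By Lemma \ref{lemm:jets}(2), $p-c$ and $|q|$ are $O(\delta)$ in $L^2$ on the initial arcs of $\alpha$ and $\beta$.
The quantities $\rho$, $\eta$ and $\sum w_jF_j$ at an end are smooth functions of $U_i,A,E,N$.
By the same lemma, they differ from their starred values by $O(\delta)$.
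Thus each term of $\cE_c$ is $O(\delta^2)$ on the cut at $t=0$.
\end{proof}

\begin{lemm}\label{lemm:later}
For every $t\in\R$ there is $R\in O(d)$ such that $\dist(R\,D(t),D_*(0))=O(\delta)$.
\end{lemm}

\begin{proof}
Shift the parameters so that $u=v=0$ is the end $i=0$ of $X$ at time $t$, and also the end $i=0$ of the rotating string at time $0$.
For both strings, choose the frame of $\beta$ by applying \eqref{eq:newframe} to that of $\alpha$.

\emph{Step 1: comparison of frames.}
By \eqref{eq:bounds} and Lemma \ref{lemm:initial}, $p-c$ and $q$ are $O(\delta)$ in $L^2(0,L)$ for $\alpha$ and in $L^2(-L,0)$ for $\beta$.
Also $W_{c,i}=O(\delta^2)$ everywhere.
By the uniform convexity of $V$, the coordinates $(\zeta_i,\eta_i,\rho_i,w_i)$ of $U_i$ differ everywhere by $O(\delta)$ from the constant coordinates of $U_{i*}$.

Let $\Lambda$ be the Lorentz transformation with $\Lambda\cF_\alpha(0)=\cF_{\alpha*}(0)$. It preserves time orientation.
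Then $\Lambda U_0(0)=U_{0*}(0)+O(\delta)$, and \eqref{eq:newframe} gives $\Lambda\cF_\beta(0)=\cF_{\beta*}(0)+O(\delta)$.
Gronwall's inequality for the linear system \eqref{eq:frenet} now yields
\begin{equation}\label{eq:close}
\begin{gathered}
\Lambda\cF_\alpha=\cF_{\alpha*}+O(\delta),\quad \Lambda U_0=U_{0*}+O(\delta)\quad\text{on }[0,L],\\
\Lambda\cF_\beta=\cF_{\beta*}+O(\delta),\quad \Lambda U_1=U_{1*}+O(\delta)\quad\text{on }[-L,0].
\end{gathered}
\end{equation}

\emph{Step 2: removal of the boost.}
Formula \eqref{eq:P} for the cut $(0,0)$, together with \eqref{eq:close} and $L=L_*+O(\delta)$, gives $\Lambda P=P_*+O(\delta)$.
We also have $P=P_*+O(\delta)$, and $P_*$ lies on the positive time axis.
Hence there are boosts $\Lambda_1$ and $\Lambda_2$, both equal to $\mathrm{id}+O(\delta)$, that map this axis to the rays through $P$ and $\Lambda P$, respectively.
Then $R=\Lambda_2^{-1}\Lambda\Lambda_1$ belongs to $O(d)$, and $\Lambda=R+O(\delta)$.
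So \eqref{eq:close} holds with $R$ in place of $\Lambda$.

\emph{Step 3: comparison of states.}
The points of $X$ at time $t$ are $(u(y),v(y))$, where
\[
\int_0^{u(y)}A^0\,du=y=\int_{v(y)}^0B^0\,dv,\qquad 0\leq y\leq\ell,\qquad u(\ell)-v(\ell)=L.
\]
In particular $u(y)\in[0,L]$ and $v(y)\in[-L,0]$.
On these intervals $A^0$ and $B^0$ equal $\omega^{-1/2}+O(\delta)$. Therefore
\[
u(y)=\sqrt\omega\,y+O(\delta),\qquad v(y)=-\sqrt\omega\,y+O(\delta),\qquad \ell=\frac{L_*}{2\sqrt\omega}+O(\delta)=\ell_*+O(\delta).
\]
All starred fields have bounded derivatives on $\R$.
Hence $R\cF_\alpha(u(y))=\cF_{\alpha*}(\sqrt\omega\,y)+O(\delta)$, and the corresponding estimates hold for $\cF_\beta$ and for the velocities of the two ends.
By Lemma \ref{lemm:jets}(1) and the $L^2$-bounds on $p-c$ and $q$, the functions $R\va-\va_*$ and $R\vb-\vb_*$ are $O(\delta)$ in $H^3(0,\ell)$.
Here $\va_*$ and $\vb_*$ are continued to $\R$ by their explicit formulas.
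Rescaling them by $\ell_*$ instead of $\ell$ adds an error $O(|\ell-\ell_*|)=O(\delta)$.
\end{proof}

\subsection{The stability theorem}
It remains to exclude cusps and to locate the plane of rotation.

\begin{theo}\label{theo:stability}
For all $d\geq2$ and $m_0,m_1,\omega>0$ there are $\delta_0,C>0$ with the following property.
Let $X$ be a string in $\R^{1,d}$, defined near $t=0$, with $\delta=\dist(D(0),D_*(0))\leq\delta_0$.
Then $X$ extends uniquely to a string on $\R$. This string is embedded, and
\[
\sup_{t\in\R}\ \inf_{t'\in\R}\ \dist\bigl(D(t),D_*(t')\bigr)\leq C\delta.
\]
\end{theo}

\begin{proof}
Fix $t$, and take $R$ from Lemma \ref{lemm:later}.
For the rotating string at time $0$,
\[
\tfrac12(\va_*-\vb_*)\cdot\ve_1=\cos\omega\sigma\geq\min_i\cos\vartheta_i>0.
\]
So $Rx_\sigma\cdot\ve_1=\frac12R(\va-\vb)\cdot\ve_1>0$ if $\delta_0$ is small.
Thus $\va\neq\vb$ everywhere, and $x(t,\cdot)$ is injective.
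The extension is therefore an embedded string on $\R$. It is unique by Proposition \ref{prop:extension}.

Let $x_i$ be the positions of the ends, and let arrows denote spatial parts. Consider the center of energy and the spin,
\[
\bar x=\frac1{P^0}\Bigl(\int x\,d\sigma+\sum_im_iU_i^0x_i\Bigr),\qquad
S=\int(x-\bar x)\wedge x_t\,d\sigma+\sum_im_i(x_i-\bar x)\wedge\vec U_i.
\]
By Fact \ref{fact:gauge}, $P^0\bar x-t\vec P$ and $S+\bar x\wedge\vec P$ are constant, so $S$ is constant.
Moreover, $S$ is an $O(d)$-equivariant function of the state, and it is Lipschitz near $D_*(0)$.
Evaluating it at times $0$ and $t$, we get $S=S_*+O(\delta)$ and $R\,S=S_*+O(\delta)$.

Since $S_*$ is a positive multiple of $\ve_1\wedge\ve_2$, it follows that
\[
R^{-1}\ve_1\wedge R^{-1}\ve_2=\ve_1\wedge\ve_2+O(\delta).
\]
So $(R^{-1}\ve_1,R^{-1}\ve_2)$ is within $O(\delta)$ of a positively oriented orthonormal basis of the $(\ve_1,\ve_2)$-plane.
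Consequently $R^{-1}D_*(0)$ is within $O(\delta)$ of $D_*(t')$ for some $t'$, and Lemma \ref{lemm:later} completes the proof.
\end{proof}

\begin{rema}
The infimum over the phase $t'$ is needed, because strings that rotate with nearby angular velocities drift out of phase.
The assumption that $X$ exists near $t=0$ only imposes the compatibility conditions for a smooth solution at the two ends.
For instance, it holds for every small smooth perturbation of the unit fields $\va_*,\vb_*$ that is supported in $(0,\ell_*)$.
\end{rema}

\section{Global behavior of large non-degenerate strings}
Proposition \ref{prop:energy} requires no smallness.
In this section, we use it to bound arbitrary non-degenerate strings, and we show that they form no cusps when $d=2$.

\subsection{Uniform bounds}

\begin{prop}\label{prop:frames}
In the setting of Proposition \ref{prop:extension}, the fields $\cF_\alpha,\cF_\beta,U_0,U_1$ are bounded on $\R$.
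The functions $A^0$, $B^0$ and $\ell$ lie between positive constants, and $\va,\vb$ are bounded in $H^3$ uniformly in $t$.
\end{prop}

\begin{proof}
Given $s$, let $\Lambda$ be the Lorentz transformation with $\Lambda\cF_\alpha(s)=\cF_\alpha(0)$.
All bounds below are independent of $s$.
By \eqref{eq:bounds} with $c=0$ and Gronwall's inequality, $\Lambda\cF_\alpha$ is bounded on $[s,s+L]$.
The coordinates of $U_0$ and $U_1$ are bounded.
Using \eqref{eq:newframe}, we see in turn that $\Lambda U_0(s)$, $\Lambda\cF_\beta(s)$ and $\Lambda U_1(s)$ are bounded.
By \eqref{eq:P} for the cut $(s,s)$, so is $\Lambda P$.

Now $P$ is a fixed timelike vector, and its stabilizer is compact. Hence $\Lambda$ and $\Lambda^{-1}$ are bounded, which proves the first claim.
Since $A$ is null, $N$ is bounded and $\ip AN=-1$, the function $A^0$ has a positive lower bound. The same holds for $B^0$.
The remaining claims follow from $L=\int_0^\ell(1/A^0+1/B^0)\,dy$, from \eqref{eq:bounds}, and from Lemma \ref{lemm:jets}(1).
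\end{proof}

\subsection{Global regularity in the plane}

\begin{theo}\label{theo:plane}
Let $X$ be a string in $\R^{1,2}$ whose Gaussian curvature vanishes nowhere at $t=0$.
Then $X$ extends uniquely to a string on $\R$.
At every time the curve $x(t,\cdot)$ is a graph over a segment.
Moreover, $\va$ and $\vb$ are bounded in $H^3$, and $|\va-\vb|$ has a positive lower bound, uniformly in $t$.
\end{theo}

\begin{proof}
Write $A=A^0(1,\cos\theta,\sin\theta)$ and $B=B^0(1,\cos\varphi,\sin\varphi)$ with smooth functions $\theta(u)$ and $\varphi(v)$.
Then $\det\cF_\alpha=(A^0\theta')^3$ and $\det\cF_\beta=(B^0\varphi')^3$.
For $d=2$ we have $\det J=1$, so these non-zero determinants agree by \eqref{eq:newframe}.
After a reflection of $\R^2$ if necessary, $\theta'>0$ and $\varphi'>0$.

Put $\Delta=\theta(u)-\varphi(v)$. Then $\va=\vb$ exactly where $\Delta\in2\pi\mathbb Z$.
On the edges,
\[
A^0B^0(1-\cos\Delta)=-\ip AB=2\rho_i^2.
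\]
By Proposition \ref{prop:frames} and the lower bound on $\rho_i$, the distance from $\Delta$ to $2\pi\mathbb Z$ has a positive lower bound on both edges.
The same is true on the compact initial curve, where $X$ is an immersion.
The union of these three curves is connected.
So, after adding a multiple of $2\pi$ to $\theta$, we have $\varepsilon\leq\Delta\leq2\pi-\varepsilon$ on both edges for some $\varepsilon>0$.

At a fixed time, $\theta$ increases and $\varphi$ decreases with $y$.
Hence $\Delta$ is monotone in $y$, and $\varepsilon\leq\Delta\leq2\pi-\varepsilon$ on the whole strip.
This gives the lower bound on $|\va-\vb|$, so $X$ is a string on $\R$.
Finally, with $\psi=(\theta+\varphi)/2$,
\[
x_\sigma=\sin(\Delta/2)\,(-\sin\psi,\cos\psi),\qquad |\psi_y|\leq\tfrac12\Delta_y.
\]
At each time, $\psi$ therefore ranges over an interval of length less than $\pi$, and the curve is a graph.
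\end{proof}

\begin{rema}
If $\va(y_1)=\vb(y_2)$ at $t=0$ for some $y_2<y_1$, then the characteristics from these points meet at a cusp at time $(y_1-y_2)/2$.
This can happen for degenerate states when $d=2$, and for non-degenerate states when $d\geq3$.
So neither hypothesis of Theorem \ref{theo:plane} can simply be dropped.
\end{rema}

\appendix
\section{A Lax pair and higher conservation laws}
Here we show that $\cE_c$ is accompanied by infinitely many further conserved quantities, and we use them to bound all derivatives.
We combine the path-ordered exponentials of Pohlmeyer \cite{Pohlmeyer} with the double-row monodromy of Sklyanin \cite{Sklyanin}.
For other open strings, this type of monodromy appears in \cite{MV,LZ}.
Integrable hierarchies for null curves in dimensions three and four are studied in \cite{MN,AGL}.
What we need in addition is the reflection matrix of a point mass, together with the signs of the leading terms of the densities.

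\subsection{The monodromy}
Let $\mathrm{Cl}$ be the complexified Clifford algebra of $\R^{1,d}$, in which $YZ+ZY=2\ip YZ$.
Let $\tr$ denote the scalar part. It satisfies $\tr(xy)=\tr(yx)$.
For a reflection \eqref{eq:reflection} and $\lambda\in\mathbb C$, put $K=1+(2\lambda/k)U$.
We have $AU-U\tilde A=AU+UA+2\rho=0$ and $U'=\frac k2(A-\tilde A)$. Hence
\begin{equation}\label{eq:K}
K'=\lambda(AK-K\tilde A).
\end{equation}
Define $T_\alpha$ by $\partial_sT_\alpha(s,r)=\lambda A(s)T_\alpha(s,r)$ and $T_\alpha(r,r)=1$, and define $T_\beta$ likewise.

\begin{prop}\label{prop:lax}
The monodromy $T=K_0(s_0)\,T_\beta(s_0,s_1)\,K_1(s_1)\,T_\alpha(s_1+L,s_0)$ satisfies
\[
\partial_{s_0}T=\lambda[A(s_0),T],\qquad \partial_{s_1}T=0.
\]
In particular, for every $\lambda$, its conjugacy class does not depend on the cut.
\end{prop}

\begin{proof}
By \eqref{eq:system} and \eqref{eq:K}, $K_0'=\lambda(AK_0-K_0B)$ and $K_1'=\lambda(BK_1-K_1A(\cdot+L))$.
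Differentiate the product, using $\partial_rT_\alpha(s,r)=-\lambda T_\alpha(s,r)A(r)$ and the same formula for $T_\beta$.
\end{proof}

\begin{rema}
Along an edge, the generating curves are translates of $X\pm m_iU_i$.
So they are related by a Lorentzian version of the bicycle correspondence, which in Euclidean space is known to preserve the conjugacy class of a monodromy \cite{BLPT}.
\end{rema}

\subsection{Local conservation laws}
Fix a constant frame $(\sA,\sE,\sN,\sF_j)$ with the same inner products as $\cF$.
Put $\mathsf q=\sum q_j\sF_j$, $\mathsf w=\sum w_j\sF_j$, and
\begin{gather*}
\Gamma=\sA-\tfrac12\sN\sE,\qquad \Xi=\tfrac12\sA(p\sE-\mathsf q),\\
\cK=\Bigl(1-\tfrac k2\bigl(z^{-1}\rho\sN+z^{-2}(\eta\sE+\mathsf w)+z^{-3}\zeta\sA\bigr)\Bigr)\bigl(1+z^{-1}k\rho\,\sE\sA\bigr).
\end{gather*}

\begin{lemm}\label{lemm:gauge}
Every reflection satisfies $\cK'=(z\Gamma+z^{-1}\Xi)\cK-\cK(z\Gamma+z^{-1}\tilde\Xi)$ for all $z\neq0$.
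\end{lemm}

\begin{proof}
After a Lorentz transformation, $\cF$ equals the constant frame at one point.
The commutators of the bivector $\Theta=\frac12\sN\sE-\Xi$ with $\sA,\sE,\sN,\sF_j$ reproduce the right sides of \eqref{eq:frenet}.
Let $g'=g\Theta$, with $g=1$ at that point. Then conjugation by $g$ maps the constant frame to $\cF$.

Since $UYU^{-1}=JY$, conjugation by $\tilde g=Ug(1+k\rho\,\sE\sA)$ maps the constant frame to the frame \eqref{eq:newframe}.
The element $\tilde g^{-1}\tilde g'$ is a bivector, and a bivector is determined by its commutators with vectors. So $\tilde g^{-1}\tilde g'=\tilde\Theta$.
By \eqref{eq:K}, the element
\[
\Phi=g^{-1}K\tilde g=\bigl(\zeta\sA+\eta\sE+\rho\sN+\mathsf w-2\lambda/k\bigr)(1+k\rho\,\sE\sA)
\]
satisfies $\Phi'=(\lambda\sA-\Theta)\Phi-\Phi(\lambda\sA-\tilde\Theta)$.
Now divide by $-2\lambda/k$, put $\lambda=z^2$, and apply the automorphism $\sA\mapsto z^{-1}\sA$, $\sN\mapsto z\sN$ of $\mathrm{Cl}$.
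\end{proof}

Let $\cP$ be the ring of real polynomials in $p$, the components of $q$, and their derivatives.
Let $\cR=\cP[\rho,\rho^{-1},\eta,w]$, with the derivation extended by \eqref{eq:ode}.
We give $p^{(i)}$ and $q^{(i)}$ weight $i+2$, give $\eta$ and $w$ weight $1$, and give $\rho^{\pm1}$ weight $0$.
The derivation raises weights by at most $1$.
The substitution \eqref{eq:newcurv} defines a map $f\mapsto\tilde f$ from $\cP$ to $\cR$.
It raises neither the weight nor the order of the derivatives of $p$ and $q$.
At a given point, $\rho>0$, $\eta$, $w$ and the jets of $p,q$ can be prescribed freely. So Lemma \ref{lemm:gauge} is an identity over $\cR$.

\begin{prop}\label{prop:higher}
For $j\geq1$, put $\varepsilon_j=1$ if $j\equiv0,1\pmod4$, and $\varepsilon_j=-1$ otherwise.
There are an $O(d-2)$-invariant density
\[
\nu_j=(p^{(j)})^2+\varepsilon_j2^{j+1}|q^{(j)}|^2+\nu_j^\circ\in\cP
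\]
and an element $\Omega_j\in\cR$ such that $\nu_j-\tilde\nu_j=\Omega_j'$.
Both $\nu_j^\circ$ and $\Omega_j$ have weight at most $2j+4$, and they contain derivatives of $p,q$ only of order at most $j-1$.
\end{prop}

\begin{proof}
\emph{Step 1: diagonalization.}
We use the formal diagonalization of \cite{DS}. One computes
\[
\Gamma^2=-\tfrac12(\sA\sN-\sN\sA)\sE,\qquad \Gamma^3=\sE\sA-\tfrac12\sN,\qquad \Gamma^4=1.
\]
For $r^4=1$, let $\Pi_r=\frac14\sum_{l=0}^3r^{-l}\Gamma^l$ be the spectral projectors of $\Gamma$.
Call $x\in\mathrm{Cl}$ \emph{diagonal} if it commutes with $\Gamma$, and \emph{off-diagonal} if $\Pi_rx\Pi_r=0$ for all $r$.
These two subspaces are complementary, and $[\Gamma,\cdot\,]$ is invertible on the second.

We look for $G=1+\sum_{n\geq2}G_nz^{-n}$ and $H=\sum_{n\geq1}H_nz^{-n}$, with $G_n$ off-diagonal and $H_n$ diagonal, such that
\[
G'=(z\Gamma+z^{-1}\Xi)G-G(z\Gamma+H).
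\]
With $G_0=1$ and $G_1=0$, this means
\begin{equation}\label{eq:recursion}
H_n-[\Gamma,G_{n+1}]=\Xi G_{n-1}-G_n'-\sum_{m=1}^{n-1}G_{n-m}H_m,\qquad n\geq1.
\end{equation}
The recursion determines $G_n,H_n\in\mathrm{Cl}\otimes\cP$ uniquely, and they are homogeneous of weights $n$ and $n+1$.
It is equivariant under $O(d-2)$, so $h_n=\tr(\Pi_1H_n)$ is invariant.

\emph{Step 2: behavior under reflection.}
The series $Z=G^{-1}\cK\tilde G$ has constant term $1$, and its coefficient of $z^{-n}$ has weight at most $n$.
By Lemma \ref{lemm:gauge},
\[
Z'=(z\Gamma+H)Z-Z(z\Gamma+\tilde H).
\]
The off-diagonal part of $Z$ satisfies the same equation.
Its first non-zero coefficient would commute with $\Gamma$, which is impossible. So $Z$ is diagonal.
On diagonal elements, $\tr(\Pi_1\,\cdot\,)$ is a trace, and we get
\[
\bigl(\tr(\Pi_1\log Z)\bigr)'=\tr(\Pi_1Z^{-1}Z')=\tr\bigl(\Pi_1(H-\tilde H)\bigr).
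\]
Thus $h_n-\tilde h_n$ is the derivative of an element of $\mathbb C\otimes\cR$ of weight at most $n$.

\emph{Step 3: the quadratic terms.}
By \eqref{eq:recursion}, $h_{2j+3}=\tr(\Pi_1\Xi G_{2j+2})$.
Also by \eqref{eq:recursion}, for $r\neq1$ the linear part of $\Pi_rG_{2j+2}\Pi_1$ is $(1-r)^{-2j-1}\Pi_r\Xi^{(2j)}\Pi_1$.
So $h_{2j+3}$ has no linear part, and its quadratic part is
\begin{equation}\label{eq:quadratic}
\sum_{r\neq1}(1-r)^{-2j-1}\tr\bigl(\Pi_1\Xi\,\Pi_r\Xi^{(2j)}\bigr).
\end{equation}
Put $\mathsf y=p\sE-\mathsf q$, so that $\Xi=\frac12\sA\mathsf y=-\frac12\mathsf y\sA$.
The elements $1,\sA,\Gamma^2,\sE\sA$ vanish when placed between two factors $\sA$.
Inside the trace we may therefore replace $\Pi_r$ by $-\frac18\sN(r^{-1}\sE+r)$, and likewise for $\Pi_1$.
We move all factors $\sA,\sN$ to the left and use $\sN\sA\sN\sA=-2\sN\sA$ and $\tr(\sN\sA)=-1$. This gives
\begin{align*}
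\tr\bigl(\Pi_1\Xi\,\Pi_r\Xi^{(2j)}\bigr)
&=\tfrac1{128}\tr\bigl((1-\sE)\,\mathsf y\,(r-r^{-1}\sE)\,\mathsf y^{(2j)}\bigr)\\
&=\tfrac1{128}\bigl((r+r^{-1})\,p\,p^{(2j)}+(r-r^{-1})\,q\cdot q^{(2j)}\bigr).
\end{align*}
Since $2\operatorname{Re}\bigl(\mathrm i(1-\mathrm i)^{-2j-1}\bigr)=-\varepsilon_j2^{-j}$, the sum \eqref{eq:quadratic} equals
\[
-2^{-2j-7}\bigl(p\,p^{(2j)}+\varepsilon_j2^{j+1}q\cdot q^{(2j)}\bigr).
\]

\emph{Step 4: normalization.}
Put $\nu_j=(-1)^{j+1}2^{2j+7}\operatorname{Re}h_{2j+3}+\chi'$, where $\chi\in\cP$ has weight $2j+3$ and is chosen as follows.
Integration by parts brings the quadratic terms to the stated form.
A monomial of weight $2j+4$ with at least three factors contains at most $2j-2$ derivatives in total.
So integration by parts also reduces the order of each of its factors to at most $j-1$.
Averaging $\chi$ over $O(d-2)$ preserves these properties and makes $\nu_j$ invariant.

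By Step 2, $\nu_j-\tilde\nu_j=\Omega_j'$ for some $\Omega_j\in\cR$ of weight at most $2j+3$.
If $\Omega_j$ contained a derivative of $p$ or $q$ of order at least $j$, then $\Omega_j'$ would contain one of order at least $j+1$.
But $\nu_j-\tilde\nu_j$ contains none.
\end{proof}

\subsection{Bounds for all derivatives}
The densities with $\varepsilon_j=1$ have a positive definite leading part, and there are infinitely many of them. This leads to our last result.

\begin{theo}\label{theo:allorders}
Let $d\geq2$, and let $X$ be a string whose state $D(0)$ is non-degenerate, extended as in Proposition \ref{prop:extension}.
Then for every $n$,
\[
\sup_{t\in\R}\bigl(\|\va\|_{C^n[0,\ell]}+\|\vb\|_{C^n[0,\ell]}\bigr)<\infty.
\]
In particular, this holds for the strings in Theorems \ref{theo:stability} and \ref{theo:plane}.
\end{theo}

\begin{proof}
Let $j$ be a positive multiple of $4$.
As in Proposition \ref{prop:energy}, the number
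\[
\int_{s_0}^{s_1+L}\nu_j^\alpha\,du+\int_{s_1}^{s_0}\nu_j^\beta\,dv+\Omega_{j,0}(s_0)+\Omega_{j,1}(s_1)
\]
does not depend on the cut. The choice of the frames $F_i$ does not matter here, because $\nu_j$ is invariant.

Take the cut $(s,s-L/2)$, so that both intervals have length $L/2$.
Let $\mathcal N$ be $1$ plus the sum of the $H^j$-norms of $(p,q)$ on these two intervals.
The $L^2$-norms are bounded by \eqref{eq:bounds}.
The Gagliardo--Nirenberg inequality therefore gives
\[
\sup|p^{(i)}|+\sup|q^{(i)}|\leq C\,\mathcal N^{(i+1/2)/j},\qquad 0\leq i\leq j-1,
\]
on the closed intervals, with $C$ independent of $s$.

Consider a monomial of $\nu_j^\circ$ or $\Omega_j$ that has $m$ factors among the $p^{(i)}$ and $q^{(i)}$, of orders $i_1,\dots,i_m\leq j-1$.
Its other factors $\rho^{\pm1},\eta,w$ are bounded.
If $m\leq2$, then $\sum_l(i_l+\frac12)\leq2j-1$.
If $m\geq3$, then the bound on the weight gives
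\[
\sum_l\bigl(i_l+\tfrac12\bigr)\leq2j+4-\tfrac32m\leq2j-\tfrac12.
\]
The conservation law thus yields $\mathcal N^2\leq C\,\mathcal N^{2-1/(2j)}$, so $\mathcal N$ is bounded uniformly in $s$.

Since $j$ can be arbitrarily large, all derivatives of $p$ and $q$ are bounded on $\R$ for both curves.
By \eqref{eq:frenet} and Proposition \ref{prop:frames}, all derivatives of $A$ and $B$ are bounded, while $A^0$ and $B^0$ are bounded below.
The claim follows from $(1,\va)=A/A^0$ and $d/dy=(A^0)^{-1}d/du$, and from the corresponding formulas for $\vb$.
\end{proof}

\end{document}
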